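\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Ample Tangent Sheaves without Rational Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

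\begin{abstract}
We give a new proof of Sieder's theorem that projective spaces are the
only normal complex projective varieties with ample tangent sheaf.
Singularities are excluded by an elementary argument with differential
operators. The smooth case, which is Mori's theorem, is then deduced from
a single extremal contraction.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this note is the following result of Sieder \cite{Sieder}.

\begin{mainthm}
Let $X$ be a normal complex projective variety whose tangent sheaf is
ample. Then $X$ is a projective space.
\end{mainthm}

For smooth $X$ this is the complex case of Mori's solution of Hartshorne's
conjecture \cite{Mori}. Sieder's proof, the only one we know for singular
$X$, rests on three deep results. Vector fields are lifted to a functorial
resolution, the resolution is uniruled by the criterion of Miyaoka and
Mori \cite{MM}, and it is recognised as $\PP_n$ by the theorem of Cho,
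Miyaoka and Shepherd-Barron \cite{CMSB} (see also \cite{Kebekus}). This
last theorem is a considerable strengthening of Mori's and depends on the
theory of minimal rational curves.

We use none of the three. We show directly that $X$ is smooth, with no
tools beyond Serre vanishing, the Nullstellensatz and Krull's intersection
theorem. Mori's theorem then finishes the proof. But the same construction
also settles the smooth case in one page, using the standard vanishing and
contraction theorems, and we include that argument. Neither part uses the
existence or deformation of rational curves, or reduction to positive
characteristic.

\subsubsection*{Outline of our proof}

We work with the Atiyah extension $0\to\cO_X\to\cA\to\cT_X\to0$ of a
hyperplane bundle. Since this bundle has no connection on any curve, every
complete curve in $\PP(\cA)$ lying over the smooth locus of $X$ meets
$\PP(\cT_X)$ (Lemma~\ref{lem:curves}). We apply this twice.

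First, it shows that the cone over $X$ carries so many differential
operators of degree $-1$ that their common kernel has finite dimension
(Lemma~\ref{lem:kernel}). The operators preserve each power $\cI^a$ of an
ideal defining $\Sing(X)$, so they kill the forms of least degree in
$\cI^a$. A finite-dimensional space cannot contain non-zero forms from
every $\cI^a$ unless $\Sing(X)$ is empty (Proposition~\ref{prop:smooth}).

Secondly, for smooth $X$ it shows that $\PP(\cA)$ is a Fano manifold. The
general fibre of a second contraction of $\PP(\cA)$ is a projective space
that maps isomorphically onto $X$.

Several ingredients are borrowed. Lemma~\ref{lem:curves} is Atiyah's
obstruction \cite{Atiyah}, in a form found for manifolds in
\cite[Proposition~2.7]{GW}; compare also \cite{Gieseker} and \cite{HP}.
Derivations of negative degree on the cone were used by Wahl \cite{Wahl}.
Hsiao \cite{Hsiao} showed that differential operators of negative degree
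force the tangent bundle of a manifold to be big (see also
\cite{Mallory}), and Lemma~\ref{lem:kernel} goes in the opposite
direction. The invariance of the singular locus under derivations goes
back to Seidenberg \cite{Seidenberg}. For smooth $X$, the pair $(X,\cA)$
falls under a conjecture of Mukai proved in \cite{YZ,Peternell,Fujita92}.
We do not quote that result, but the idea of contracting $\PP(\cA)$ comes
from this circle of work, and the argument excluding a birational
contraction is Fujita's \cite{Fujita87}.

\section{Preliminaries}\label{sec:prelim}

We work over $\C$ and write $\PP(\mathcal E)=\Proj\Sym\mathcal E$. The
tangent sheaf $\cT_X$ is the dual of $\Omega_X$, that is, the sheaf of
derivations of $\cO_X$. As in \cite{Sieder}, a coherent sheaf $\mathcal E$
is \emph{ample} if, for each coherent $\mathcal F$, the sheaf
$\mathcal F\otimes S^m\mathcal E$ is globally generated for all $m\gg0$.

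Fix a projective variety $X\subset\PP_N$ of dimension $n\geq1$. Put
$\cR=\bigoplus_{k\in\mathbb Z}\cO_X(k)$, so that $Y=\Spec_X\cR$ is the
affine cone over $X$ without its vertex.

\begin{defn}[Atiyah sheaf]
Let $\cA$ be the sheaf of degree-preserving $\C$-derivations of $\cR$. The
\emph{Euler derivation} $\theta\in H^0(X,\cA)$ multiplies $\cO_X(k)$ by
$k$.
\end{defn}

A local generator $t$ of $\cO_X(1)$ gives $\cR=\cO_X[t,t^{-1}]$ and
$\cA=\cO_X\theta\oplus\cT_X$, where vector fields act on the coefficients.
Hence there is a locally split exact sequence
\[
0\longrightarrow\cO_X\xrightarrow{\ \theta\ }\cA\longrightarrow\cT_X
\longrightarrow0 .
\]
Let $p\colon P=\PP(\cA)\to X$ be the projection, $\xi$ the tautological
class and $H$ the class of $p^*\cO_X(1)$. The section $\theta$ of
$\cO_P(\xi)$ has zero scheme $Q=\PP(\cT_X)$.

If $\cT_X$ is ample, then so is $\xi|_Q$. Indeed, $q\xi-H$ is globally
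generated on $Q$ for some $q>0$, and $\xi+lH$ is ample for some $l>0$. So
$(lq+1)\xi=l(q\xi-H)+(\xi+lH)$ is ample on $Q$.

\begin{defn}[operators and symbols]
Let $\cD_m$ be the sheaf of operators on $\cR$ spanned over $\cO_X$ by the
compositions of at most $m$ local sections of $\cA$. Thus $\cD_0=\cO_X$,
and we set $\cD_{-1}=0$. Put $\cG_m=\cD_m/\cD_{m-1}$ and
$\cG=\bigoplus_m\cG_m$. Sections of $\cD_m(-1)=\cO_X(-1)\otimes\cD_m$ act
on $\cR$, lowering degrees by one. Their images in $\cG_m(-1)$ are their
\emph{symbols}.
\end{defn}

The commutator of two derivations is a derivation, and that of a
derivation and a function is a function. So $\cG$ is a quotient algebra of
$\Sym\cA$. The sheaf $\cD_m$ is coherent, being a locally finitely
generated submodule of the constant sheaf of operators on the generic
stalk of $\cR$. Over the smooth locus of $X$ the pull-back of $\cA$ to $Y$
is the tangent bundle of $Y$. There $\cG=\Sym\cA$, and the symbol is the
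usual principal symbol of a differential operator on $Y$.

\begin{prop}\label{prop:basic}
\leavevmode
\begin{enumerate}
\item Multiplication by $\theta$ is injective on $\cG$.
\item There is an ideal sheaf $\cI\neq0$ with zero set $\Sing(X)$ such
that $\cD_m(-1)$ maps $\cI^a(k)$ to $\cI^a(k-1)$ for all $a$, $k$ and $m$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Locally a section of $\cD_m$ has the form $\sum_j\theta^j\delta_j$,
where $\delta_j$ is an $\cO_X$-linear combination of compositions of at
most $m-j$ vector fields. It sends $ft^k$ to $\sum_jk^j\delta_j(f)t^k$ for
every integer $k$, so the operators $\delta_j$ are unique. Hence $\cG$ is
locally a polynomial ring in $\theta$.

(2) Let $\cI$ be the $n$-th Fitting ideal of $\Omega_X$, that is, the
Jacobian ideal. A local vector field $v$ defines an automorphism
$1+\epsilon v$ of $\cO_X[\epsilon]$ over $\C[\epsilon]$, where
$\epsilon^2=0$. It preserves the $n$-th Fitting ideal of the relative
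differentials, which is $\cI[\epsilon]$. Thus $v(\cI)\subset\cI$, and
$v(\cI^a)\subset\cI^a$ by the Leibniz rule. The claim follows from the
local form in~(1).
\end{proof}

The next three theorems are needed only by a reader who does not wish to
quote Mori's theorem. All three have cohomological proofs in
characteristic zero.

\begin{thm}[{Kawamata--Viehweg vanishing, \cite[Theorem~1-2-3]{KMM}}]
\label{thm:KV}
Let $f\colon V\to W$ be a surjective morphism of projective varieties with
$V$ smooth, and let $D$ be a nef divisor on $V$. Suppose that $f$ is
birational, or that $W$ is a point and $D$ is big. Then
$R^if_*\cO_V(K_V+D)=0$ for $i>0$.
\end{thm}

\begin{thm}[{cone and contraction theorem, \cite[\S3-2, \S4-2]{KMM}}]
\label{thm:cone}
Let $V$ be a projective manifold with $-K_V$ ample. Its closed cone of
curves is spanned by finitely many extremal rays, each containing the
class of a curve. For each such ray $R$ there is a morphism
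$\varphi\colon V\to Z$ onto a normal projective variety, with
$\varphi_*\cO_V=\cO_Z$, which contracts exactly the curves with class in
$R$. Every line bundle of degree zero on $R$ is a pull-back from $Z$.
\end{thm}

\begin{thm}[\cite{KO}]\label{thm:KO}
Let $F$ be a projective manifold of dimension $d\geq1$ with $-K_F\sim rL$,
where $L$ is an ample divisor and $r\geq d+1$. Then $r=d+1$ and
$F\simeq\PP_d$.
\end{thm}

\section{Projective varieties with ample tangent sheaves}

We keep the notation of Section~\ref{sec:prelim}. Our goal is:

\begin{thm}\label{thm:main}
If $X$ is normal and $\cT_X$ is ample, then $X\simeq\PP_n$.
\end{thm}

We prepare the proof with two lemmas. The first needs no positivity.

\begin{lem}\label{lem:curves}
Every complete curve $C\subset P$ with $p(C)\cap\Sing(X)=\emptyset$ meets
$Q$.
\end{lem}

\begin{proof}
Suppose that $C$ is irreducible and misses $Q$. Let
$f\colon\tilde C\to X$ be the induced map from its normalisation. The
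section $\theta$ trivialises $\xi$ on $C$, so the tautological quotient is
a map $\lambda\colon f^*\cA\to\cO_{\tilde C}$ with $\lambda(\theta)=1$.

A local generator $t$ of $\cO_X(1)$ gives another such map,
$\lambda_t(v)=v(t)/t$. The difference $\lambda_t-\lambda$ kills $\theta$,
so it is a local section of $f^*\Omega_X$. Let $\omega_t$ be its image in
$\Omega_{\tilde C}$. For a unit $u$ we have
$\omega_{ut}=\omega_t+d\log(u\circ f)$. Thus the forms $\omega_t$ define a
holomorphic connection on $f^*\cO_X(1)$, which therefore has degree zero
by the residue theorem. Now $H.C=\xi.C=0$, although $\xi+lH$ is ample for
$l\gg0$.
\end{proof}

\begin{lem}\label{lem:kernel}
Let $X$ be normal of dimension $n\geq2$ with $\cT_X$ ample. Then the space
\[
S=\Bigl\{s\in\bigoplus_kH^0(X,\cO_X(k))\Bigm|
\delta s=0\text{ for all $m$ and all }\delta\in H^0(X,\cD_m(-1))\Bigr\}
\]
has finite dimension.
\end{lem}

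\begin{proof}
Let $V_m\subset H^0(\cG_m(-1))$ be the space of symbols of global sections
of $\cD_m(-1)$, and let $c_m$ be its codimension. Let
$B\subset\Proj\cG\subset P$ be the common zero set of all the $V_m$.

\emph{Step 1: $B\cap Q$ is finite.} The class $\xi$ is ample on the closed
subscheme $Q'=\Proj(\cG/\theta\cG)$ of $Q$. For $m\gg0$, the cokernel of
the injection $\theta\colon\cG_{m-1}(-1)\to\cG_m(-1)$ has the same
cohomology as $mξ-H$ on $Q'$. Serre vanishing therefore gives exact
sequences
\[
H^0(\cG_m(-1))\xrightarrow{\ \rho_m\ }H^0(Q',m\xi-H)\to
H^1(\cG_{m-1}(-1))\to H^1(\cG_m(-1))\to0 .
\]
So $h^1(\cG_m(-1))$ is eventually non-increasing, hence eventually equal
to a constant $b$, and $\rho_m$ is surjective for $m\gg0$. The cohomology
sequence of $0\to\cD_{m-1}(-1)\to\cD_m(-1)\to\cG_m(-1)\to0$ yields
\[
h^1(\cD_m(-1))\leq h^1(\cD_{m-1}(-1))-c_m+b\qquad(m\gg0).
\]
As dimensions cannot decrease forever, $c_m\leq b$ for infinitely many
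$m$.

Suppose that $B\cap Q$ contains a curve $\Gamma$. For $m\gg0$ the
restriction $H^0(\cG_m(-1))\to H^0(\Gamma,m\xi-H)$ is surjective, by the
surjectivity of $\rho_m$ and Serre vanishing on $Q'$. It kills $V_m$, so
$c_m\geq h^0(\Gamma,m\xi-H)\to\infty$, a contradiction.

\emph{Step 2: $p(B)\neq X$.} The set $\Sing(X)\cup p(B\cap Q)$ has
codimension at least two, so a general linear curve section of $X$ avoids
it. If $p(B)=X$, then $B$ contains a complete curve lying over this
section. That curve misses $Q$, contrary to Lemma~\ref{lem:curves}.

\emph{Step 3: $S$ has finite dimension.} Choose $y\in Y$ over a smooth
point of $X$ outside the closed set $p(B)$. At $y$ the symbols are
homogeneous polynomials on $T_y^*Y$ with no common zero other than the
origin. By the Nullstellensatz, the ideal they generate contains all forms
of degree at least $M$, for some $M$.

Regard $0\neq s\in S$ as a function on $Y$. In local coordinates at $y$,
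let $s_r$ be the lowest non-zero term of its Taylor series, of degree $r$.
If $\delta\in H^0(\cD_m(-1))$ has symbol $\sigma$ at $y$, then the term of
degree $r-m$ in $\delta s=0$ is $\sigma(\partial)s_r$. So $s_r$ is killed
by every constant coefficient operator in the ideal of symbols. Some
partial derivative of order $r$ does not kill $s_r$, whence $r<M$.
Therefore $S$ embeds in $\cO_{Y,y}/\mathfrak m_y^M$.
\end{proof}

\begin{prop}\label{prop:smooth}
If $X$ is normal and $\cT_X$ is ample, then $X$ is smooth.
\end{prop}

\begin{proof}
Suppose that $X$ has a singular point $z$, so that $n\geq2$. Take $\cI$
from Proposition~\ref{prop:basic} and put
$S_a=S\cap\bigoplus_kH^0(\cI^a(k))$. For each $a$ there is a least $k$
with $H^0(\cI^a(k))\neq0$. Our operators map this space to
$H^0(\cI^a(k-1))=0$, so $S_a\neq0$. On the other hand
$\bigcap_aS_a=0$, by Krull's intersection theorem in $\cO_{X,z}$. This is
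impossible for a decreasing chain of subspaces of the finite-dimensional
space $S$.
\end{proof}

\begin{rem*}
Normality was used only to know that $\Sing(X)$ has codimension at least
two.
\end{rem*}

Theorem~\ref{thm:main} now follows from \cite{Mori}. Here is how to finish
without that reference.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:smooth}, $\cA$ is a vector bundle of rank $n+1$
with determinant $-K_X$. So $P$ is a manifold of dimension $2n$ with
$-K_P=(n+1)\xi$. Every subvariety $V\subset P$ of dimension $d\geq1$ meets
the divisor $Q\in|\xi|$, by Lemma~\ref{lem:curves}. Since $\xi|_Q$ is
ample, $\xi^d.V>0$ whether or not $V$ lies in $Q$. By the
Nakai--Moishezon criterion, $\xi$ is ample.

Theorem~\ref{thm:cone} provides an extremal ray $R$ on which $H$ is
positive, and its contraction $\varphi\colon P\to Z$. No curve is
contracted by both $p$ and $\varphi$. So the fibres of $\varphi$ are
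finite over $X$ and have dimension at most $n$.

\emph{The map $\varphi$ is not birational.} Suppose it is. Let $d$ be the
largest dimension of a fibre, so $1\leq d\leq n$. Let $E$ be a
$d$-dimensional reduced irreducible component of a fibre, and
$\nu\colon E'\to E$ a resolution. For $1\leq j\leq n+1$ we have
$-j\xi=K_P+(n+1-j)\xi$, so $R^d\varphi_*\cO_P(-j\xi)=0$ by
Theorem~\ref{thm:KV}. Since $R^{d+1}\varphi_*$ kills all coherent sheaves,
it follows that $H^d(E,\cO_E(-j\xi))=0$.

A non-zero section of $K_{E'}+j\nu^*\xi$ would give an injection
$\cO_E(-j\xi)\to\nu_*\omega_{E'}$ whose cokernel has support of dimension
less than $d$. This would force $H^d(E,\nu_*\omega_{E'})=0$, whereas that
group is $H^d(E',\omega_{E'})=\C$ by Theorem~\ref{thm:KV}. So
$K_{E'}+j\nu^*\xi$ has no sections, and by the same theorem it has no
higher cohomology. Thus $\chi(E',K_{E'}+j\nu^*\xi)$, a polynomial in $j$
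of degree exactly $d\leq n$, has $n+1$ zeros. This is absurd.

\emph{A general fibre $F$ of $\varphi$ is isomorphic to $X$.} We now know
that $F$ is a manifold with $1\leq\dim F\leq n$ and $-K_F=(n+1)\xi|_F$. By
Theorem~\ref{thm:KO}, $F\simeq\PP_n$. Hence $\dim Z=n$, and
$g=p|_F\colon F\to X$ is finite and surjective.

Let $h$ be the positive rational multiple of the hyperplane class of $X$
for which $\xi-p^*h$ vanishes on $R$. This class is pulled back from $Z$.
Therefore $\xi|_F\equiv g^*h$ and
\[
0=(\xi-p^*h)^{n+1}.(p^*h)^{n-1}=\bigl(-K_X-(n+1)h\bigr).h^{n-1},
\]
where we used $p_*\xi^n=1$ and $p_*\xi^{n+1}=c_1(\cA)=-K_X$. The
ramification divisor of $g$ is effective and has class
\[
K_F-g^*K_X\equiv g^*\bigl(-K_X-(n+1)h\bigr).
\]
Its degree with respect to the ample class $g^*h$ is thus zero, so $g$ is
\'etale. Riemann--Roch now gives $1=\chi(\cO_F)=\deg(g)\,\chi(\cO_X)$.
Hence $\deg g=1$ and $X\simeq F\simeq\PP_n$.
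\end{proof}

\end{document}
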